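\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\title{On the finiteness of minimal two-spheres\\ in generic four-manifolds}
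\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a generic Riemannian metric on a closed $4$--manifold has only finitely many simple minimal two-spheres of area below any given bound.
In particular, the energy spectrum of harmonic two-spheres is discrete.
The main step is to exclude necks at the points where minimal surfaces cross.
This is done by a Zariski density argument for rational null curves.
\end{abstract}

\section{Introduction}

Since the work of Sacks and Uhlenbeck \cite{SU81}, minimal two-spheres have been known to govern the failure of compactness for harmonic maps from surfaces.
This article is concerned with how many of them there are.

\begin{definition}
Let $(M,g)$ be a closed Riemannian manifold.
A \textbf{minimal surface} is a non-constant, weakly conformal, harmonic map $f\colon S\to M$ from a closed connected surface $S$, orientable or not, with a conformal structure.
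It is \textbf{simple} if it does not factor through a branched cover of degree greater than one.
Minimal surfaces which differ by a reparametrization are identified.
\end{definition}

Every minimal surface is a branched cover of a simple one \cite{GOR73}.
Branched covers come in families, so only simple minimal surfaces can be counted.

\begin{question}\label{Q}
Does a generic metric have only finitely many simple minimal surfaces of given topology and bounded area?
\end{question}

For embedded surfaces in $3$--manifolds the answer is yes.
A sequence of such surfaces subconverges to a smooth surface with multiplicity \cite{CS85,And85}.
The limit or its double cover carries a Jacobi field \cite{EM08,Sha17}, and this does not happen for generic metrics \cite{Whi17}.
For related results under index bounds see \cite{Car17,CKM17}.

In higher codimension, Moore \cite{Moo06} and White \cite{Whi17,Whi19} proved that, for generic metrics, simple minimal surfaces are immersed, self-transverse, and isolated.
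In particular, there are countably many; this is the form in which genericity is used in \cite{Pre26}.
Finiteness does not follow, because a sequence of simple minimal surfaces can degenerate.
It can converge to a branched cover, and the theorems just quoted say nothing about Jacobi fields on branched covers.
In dimension four it can also converge to a union of surfaces which cross, as conics in $\C P^2$ converge to a pair of lines.
Crossings in dimension four cannot be perturbed away.
Nevertheless, we prove the following.

\begin{theorem}\label{Thm_Spheres}
Let $M$ be a closed $4$--manifold.
For a generic Riemannian metric on $M$ and every $\Lambda>0$, there are only finitely many simple minimal two-spheres and projective planes of area at most $\Lambda$.
\end{theorem}

A non-constant harmonic map from $S^2$ is weakly conformal.
Hence it covers a simple minimal sphere or projective plane, and its energy is an integer multiple of the area of that surface.

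\begin{cor}\label{Cor}
For a generic metric on a closed $4$--manifold $M$, the energies of harmonic maps $S^2\to M$ form a closed discrete subset of $[0,\infty)$.
\end{cor}

\begin{remark}
Discreteness of the energy spectrum is a well-known conjecture for real analytic targets.
Rupflin \cite{Rup23} proved that, for generic analytic $3$--manifolds, twice the least energy is not an accumulation point.
Corollary~\ref{Cor} concerns smooth generic metrics in dimension four and covers all energy levels.
\end{remark}

Theorem~\ref{Thm_Spheres} is a special case of a result about surfaces of arbitrary topology.

\begin{definition}
A \textbf{null handle} of $f\colon S\to M$ is a subsurface $H\subset S$, diffeomorphic to a torus or a Klein bottle with a disk removed, such that $f_*\colon\pi_1(H)\to\pi_1(M)$ is trivial.
\end{definition}

\begin{theorem}\label{Thm_Main}
Let $M$ be a closed $4$--manifold.
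For a generic Riemannian metric on $M$ and every $\Lambda>0$, there are only finitely many simple minimal surfaces $f\colon S\to M$ without null handles satisfying
\[
\area(f)\le\Lambda\quad\text{and}\quad\chi(S)\ge-\Lambda.
\]
\end{theorem}

Besides spheres and projective planes, this applies to tori and Klein bottles on whose fundamental group $f$ is non-trivial.
It also applies to every surface on which no non-separating simple closed curve becomes contractible in $M$.

\begin{remark}\label{Rmk_Open}
We do not settle Question~\ref{Q} for surfaces with null handles.
That hypothesis is used once, in the proof of Proposition~\ref{Prop_Holes}, to ensure that a certain blow-up limit has genus zero.
It could be removed if Proposition~\ref{Prop_Exceptional} were known in every genus.
\end{remark}

The proof of Theorem~\ref{Thm_Main} starts from an infinite sequence of minimal surfaces converging to a finite union $V$ of minimal surfaces.
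We rescale the displacement from $V$ in order to obtain a Jacobi field on a branched cover.
Such rescalings are familiar from minimal hypersurfaces \cite{Sha17} and from the super-rigidity of pseudo-holomorphic curves \cite{Wen23}.
The danger is that the Jacobi field acquires poles at the double points of $V$.
We show that this requires a \emph{bridge}: a complete minimal surface in $\R^4$ which stays at bounded distance from the two tangent planes.
In Section~\ref{Sec_Bridges} we prove that almost no pair of planes has a bridge of genus zero.
In the absence of bridges the Jacobi field is bounded and, in addition, \emph{stationary} with respect to moving the branch points.
In Section~\ref{Sec_Jacobi} we rule out such Jacobi fields by Sard's theorem.

\paragraph{Notation}
\begin{itemize}
\item \textbf{Generic} refers to a residual subset of the space of metrics in the $C^\infty$ topology.
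\item For $f\colon S\to M$ and $B\subset M$ we write $S\cap B$ for $f^{-1}(B)$. The second fundamental form is $\II$.
\item A dot denotes the complex bilinear extension of the inner product of $\R^4$.
\end{itemize}

\section{Bridges between two planes}\label{Sec_Bridges}

\begin{definition}
Let $P_1,P_2\subset\R^4$ be transverse planes.
A \textbf{bridge} between them consists of a closed connected Riemann surface $C$, a non-empty finite set $E\subset C$, and a weakly conformal harmonic map $x\colon C\setminus E\to\R^4$ such that:
\begin{enumerate}
\item $\partial x$ is meromorphic, with a pole at each point of $E$;
\item near each point of $E$, the map $x$ stays at bounded distance from $P_1$ or from $P_2$; and
\item the image of $x$ is not contained in an affine plane.
\end{enumerate}
The pair $(P_1,P_2)$ is \textbf{exceptional} if it has a bridge with $C=\C P^1$.
\end{definition}

\begin{example}
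The coordinate axes of $\C^2$ form an exceptional pair, because of $x(t)=(t,1/t)$.
\end{example}

\begin{prop}\label{Prop_Exceptional}
The exceptional pairs are contained in a countable union of closed, nowhere dense, $\mathrm{O}(4)$--invariant subsets of the space of transverse pairs.
\end{prop}

Denote by
\[
\cQ:=\{[\alpha]\in\PP(\C^4):\alpha\cdot\alpha=0\}
\]
the null quadric.
The real and imaginary parts of $\alpha$ span a plane $P_\alpha$.
Every plane arises from exactly two points $[\alpha],[\bar\alpha]\in\cQ$.

\begin{definition}
A rational map $F$ to $\C^4$ is \textbf{adapted} to $([\alpha_1],\dots,[\alpha_4])\in\cQ^4$ if
\[
F'\cdot F'=0\quad\text{and}\quad F=\sum_{j=1}^4\phi_j\alpha_j
\]
for rational functions $\phi_j$ which vanish at $\infty$ and have pairwise disjoint sets of poles.
It is \textbf{straight} if its image lies in a complex line.
\end{definition}

Being adapted is a complex algebraic condition.
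This lets us compare two different real slices of $\cQ^4$.
One parametrizes pairs of planes.
On the other there is the following rigidity statement.
It is close in spirit to a theorem of Montiel and Ros \cite{MR91} on Gauss maps with branch values on an equator, and to an identity of Simon \cite{Sim93} for cylindrical cones.

\begin{prop}\label{Prop_Straight}
Let $e\in\R^4$ be a unit vector.
Suppose that $\alpha_j=e+in_j$ with unit vectors $n_j\in\R^4$ orthogonal to $e$.
Then every $F$ adapted to $([\alpha_1],\dots,[\alpha_4])$ is straight.
\end{prop}

\begin{proof}
Write $F=ze+G$ with $G\cdot e=0$.
Since $(z')^2+G'\cdot G'=0$, we have
\begin{equation}\label{Eq_Positive}
|G'|^2-|z'|^2=|G'|^2-|G'\cdot G'|\ge0.
\end{equation}
Equality holds precisely if $G'$ is a complex multiple of a real vector.
Up to a constant factor, the left-hand side is the density of the exterior derivative of
\[
\beta:=G\cdot\rd\bar G-z\,\rd\bar z.
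\]

Consider a pole of order $d$, say at $t=0$, whose polar part is a multiple of $e+in$.
Write $G=i\zeta n+G^\perp$ with $G^\perp\cdot n=0$.
Both $G^\perp$ and $s:=z-\zeta$ are holomorphic at $0$.
The null condition reads
\[
s'(z'+\zeta')=-(G^\perp)'\cdot(G^\perp)';
\]
hence $s'=O(|t|^{d+1})$.
Therefore,
\[
\beta+s(0)\,\rd\bar\zeta=-\zeta\,\rd\bar s-(s-s(0))\,\rd\bar\zeta-s\,\rd\bar s+G^\perp\cdot\rd\bar G^\perp
\]
is bounded near $0$.
Since $s(0)\,\rd\bar\zeta$ is exact, the integral of $\beta$ over $|t|=r$ tends to zero with $r$.

By Stokes' theorem, equality holds in \eqref{Eq_Positive} everywhere.
If $F$ is not constant, then $[G']$ is a holomorphic map to projective space with values in the real points, and so it is constant.
Thus $G'=\lambda n$ for a fixed real unit vector $n$, and $z'=\pm i\lambda$.
It follows that $F$ is straight.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Exceptional}]
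\setcounter{step}{0}
\begin{step}
If $(P_{\alpha_1},P_{\alpha_2})$ is exceptional, then there is a non-straight map adapted to $([\alpha_1],[\bar\alpha_1],[\alpha_2],[\bar\alpha_2])$.
\end{step}

Let $x$ be a bridge of genus zero, and choose the coordinate $t$ so that $\infty\notin E$.
Near a point of $E$ at which $x$ stays close to $P_\alpha$, write
\[
\partial x=(a\alpha+b\bar\alpha+\nu)\,\rd t\quad\text{with}\quad\nu\in P_\alpha^\perp\otimes\C.
\]
The component of $x$ in $P_\alpha^\perp$ is bounded and harmonic, so $\nu$ is holomorphic.
Conformality gives $2ab|\alpha|^2=-\nu\cdot\nu$.
Consequently, exactly one of $a$ and $b$ has a pole, and the polar part of $\partial x$ is a multiple of $\alpha$ or of $\bar\alpha$.
The residue is real because $x$ is single-valued; hence it vanishes.
Thus $\partial x=\rd F$ for a rational map $F$ with $F(\infty)=0$.
By partial fractions, $F$ is adapted.
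It is not straight, because $x-2\operatorname{Re}F$ is constant.

\begin{step}
Let $Y_D\subset\cQ^4$ be the set of tuples with a non-straight adapted map whose $\phi_j$ have degree at most $D$.
Then $Y_D$ is not Zariski dense.
\end{step}

By Chevalley's theorem, $Y_D$ is constructible.
If it were Zariski dense, it would contain a non-empty Zariski open set.
The set $\{[e+in]:n\perp e,\ |n|=1\}\subset\cQ$ is a totally real two-sphere in a connected complex surface.
Its fourth power is therefore contained in no proper subvariety of $\cQ^4$, and would meet $Y_D$.
This contradicts Proposition~\ref{Prop_Straight}.

\begin{step}
Conclusion.
\end{step}

The tuples $([\alpha_1],[\bar\alpha_1],[\alpha_2],[\bar\alpha_2])$ also form a totally real submanifold of $\cQ^4$ of half the real dimension.
The Zariski closure of $Y_D$ is a proper $\mathrm{O}(4)$--invariant subvariety, so it meets this submanifold in a closed nowhere dense set.
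The submanifold is a finite cover of the space of pairs of planes.
Take the union over $D$ of the images of these sets.
\end{proof}

\section{Jacobi fields on branched covers}\label{Sec_Jacobi}

Let $\Sigma\to M$ be a minimal immersion of a closed, possibly disconnected, surface whose multiple points are transverse double points.
Denote by $Z_0\subset\Sigma$ the preimage of the double points and by $N$ the normal bundle.
The second variation of area is
\[
I(\varphi)=\int_\Sigma|\nabla\varphi|^2-\langle\mathcal{R}\varphi,\varphi\rangle
\]
for a symmetric endomorphism $\mathcal{R}$ of $N$.

Let $\pi\colon\hat\Sigma\to\Sigma$ be a branched cover, possibly disconnected, which is unbranched outside a finite set $Z\supset Z_0$.
Pulling back the conformal structure, the area form, $N$, and $\mathcal{R}$ defines a Fredholm quadratic form $I_\pi$ on $W^{1,2}(\hat\Sigma,\pi^*N)$.
The elements of its kernel are smooth.
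We call them \textbf{Jacobi fields} on $\pi$.

\begin{definition}
A \textbf{motion} is a smooth family $(\Phi_s)$ of vector bundle automorphisms of $N$ with $\Phi_0=\mathrm{id}$, covering diffeomorphisms $\bar\Phi_s$ of $\Sigma$ which fix $Z_0$ pointwise.
A Jacobi field $\varphi$ on $\pi$ is \textbf{stationary} if
\begin{equation}\label{Eq_Stationary}
\left.\frac{\rd}{\rd s}\right|_{s=0}I_{\bar\Phi_s\circ\pi}(\Phi_s\varphi)=0
\end{equation}
for every motion.
\end{definition}

\begin{remark}
This is stationarity under the inner variations of Almgren's theory of multi-valued functions \cite{Alm00}.
It also parallels the critical eigensections of Taubes and Wu \cite{TW21}.
\end{remark}

The forms $\varphi\mapsto I_{\bar\Phi_s\circ\pi}(\Phi_s\varphi)$ are defined on the fixed space $W^{1,2}(\hat\Sigma,\pi^*N)$ and depend smoothly on $s$.

\begin{prop}\label{Prop_Velocity}
If $\varphi$ is a Jacobi field, then the left-hand side of \eqref{Eq_Stationary} is a linear function of the velocities of $\bar\Phi_s$ at the points of $Z$.
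\end{prop}

\begin{proof}
The generator of a motion consists of a vector field $X$ on $\Sigma$ and an endomorphism $B$ of $N$.
The derivative in \eqref{Eq_Stationary} is linear in $(X,B)$, and its integrand is bounded by a constant times
\[
(|\nabla X|+|B|)|\nabla\varphi|^2+(|X|+|\nabla X|+|B|+|\nabla B|)(|\varphi||\nabla\varphi|+|\varphi|^2).
\]
If $(X,B)$ is supported away from $Z$, then the motion lifts to $\hat\Sigma$ and defines an ordinary variation of $\varphi$.
In this case the derivative vanishes.

If $X$ vanishes on $Z$, we may therefore cut off $(X,B)$ to the disks $D_r$ of radius $r$ about $Z$.
The derivative is then at most
\[
C\int_{\pi^{-1}(D_r)}|\nabla\varphi|^2+r^{-1}|\varphi||\nabla\varphi|+r^{-1}|\varphi|^2.
\]
This tends to zero with $r$, because $\varphi$ is bounded and has finite energy.
\end{proof}

\begin{prop}\label{Prop_Sard}
Let $b\ge0$ be a smooth function on $\Sigma$ which does not vanish identically on any component.
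For almost every $t\in\R$, the form obtained by replacing $\mathcal{R}$ with $\mathcal{R}-tb$ has no non-zero stationary Jacobi field on any branched cover.
\end{prop}

\begin{proof}
Given $\pi$, choose a smooth family $\Phi_a$ of automorphisms of $N$ fixing $Z_0$, with $a$ in a ball in $\R^{2|Z\setminus Z_0|}$, such that $a$ parametrizes the nearby positions of the points of $Z\setminus Z_0$.
Countably many families $(\bar\Phi_a\circ\pi)$ contain every branched cover up to isomorphism.
It suffices to treat one of them.

We obtain a smooth family $I_{a,t}$ of Fredholm forms on $W^{1,2}(\hat\Sigma,\pi^*N)$.
A stationary Jacobi field gives a solution of
\begin{equation}\label{Eq_Critical}
\varphi\in\ker I_{a,t}\quad\text{and}\quad\partial_aI_{a,t}(\varphi)=0.
\end{equation}
Fix $(a_0,t_0)$ and set $K:=\ker I_{a_0,t_0}$.
If $K=0$, then there are no non-zero solutions nearby.
Otherwise, for $(a,t)$ near $(a_0,t_0)$ and $\kappa\in K$, there is a unique $\tilde\kappa\in\kappa+K^\perp$ which is $I_{a,t}$--orthogonal to $K^\perp$.
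Set
\[
j_{a,t}(\kappa):=I_{a,t}(\tilde\kappa).
\]
This is a smooth family of quadratic forms on $K$.
Its derivatives in $a$ and $t$ are those of $I_{a,t}$, evaluated at $\tilde\kappa$.
The solutions of \eqref{Eq_Critical} are the $\tilde\kappa$ with $\kappa\in\ker j_{a,t}$ and $\partial_aj_{a,t}(\kappa)=0$.

By unique continuation, $\partial_tj_{a_0,t_0}$ is positive definite.
Hence, for $\kappa$ in the unit sphere of $K$, the equation $j_{a,t}(\kappa)=0$ is equivalent to $t=T(a,\kappa)$ for a smooth function $T$.
Non-zero solutions of \eqref{Eq_Critical} give critical points of $T$ with critical value $t$.
By Sard's theorem these values form a null set.
Countably many such neighborhoods cover all $(a,t)$.
\end{proof}

\section{Regular metrics}

Henceforth $M$ is a closed $4$--manifold.
We use the following known results.

\begin{theorem}\label{Thm_Known}
\begin{enumerate}
\item For a generic metric, simple minimal surfaces, orientable or not, have no branch points \cite{Moo06}.
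\item For a generic metric, no closed immersed minimal submanifold has a non-zero Jacobi field \cite[Theorem 2.1]{Whi17}.
\item For a generic metric in any given conformal class, every simple minimal immersion of a closed, possibly disconnected, manifold is strongly self-transverse \cite[Theorem 2]{Whi19}.
For surfaces in a $4$--manifold this means that all multiple points are transverse double points.
\end{enumerate}
\end{theorem}

\begin{definition}\label{Def_Regular}
A metric is \textbf{regular} if all simple minimal surfaces are immersed and, for every finite collection $\Sigma\to M$ of distinct simple minimal surfaces:
\begin{enumerate}
\item all multiple points are transverse double points;
\item the pair of tangent planes at each double point is not exceptional; and
\item no branched cover of $\Sigma$ carries a non-zero stationary Jacobi field.
\end{enumerate}
\end{definition}

\begin{prop}\label{Prop_Generic}
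A generic metric is regular.
\end{prop}

\begin{proof}
By parts 1 and 2 of Theorem~\ref{Thm_Known}, we only need to consider immersions without Jacobi fields.
By the Implicit Function Theorem, such an immersion extends to a continuous family $\Sigma(g)$ over an open set $U$ of metrics.
By second countability, countably many of these families contain all such immersions.
It remains to show that each condition in Definition~\ref{Def_Regular} holds for $\Sigma(g)$ for generic $g\in U$.

The first condition is open, and it is dense by part 3 of Theorem~\ref{Thm_Known}.
Passing to countably many smaller open sets, we assume that it holds on $U$ and that the double points are labelled continuously.

\medskip
For the second condition, fix a double point $p$ and one of the closed sets from Proposition~\ref{Prop_Exceptional}.
The tangent planes at $p$ lie in this set for a closed set of metrics.
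We show that this set of metrics has empty interior.

Choose coordinates $(u,v)\in\R^2\times\R^2$ near $p$ in which the sheets are $\{v=0\}$ and $\{u=0\}$.
Add to $g$ a tensor $\sum B_{ab}\,\rd u^a\rd v^b$, with $B$ small and constant, cut off near $p$.
The induced metrics on the sheets do not change.
The first variation of area of $\{v=0\}$, in the direction of a graph $v=w(u)$, becomes $\int\langle w,E(u)\rangle$ for a small compactly supported function $E$.

Let $g_1$ be the pull-back under $(u,v)\mapsto u$ of the metric on $\{v=0\}$.
Adding $-\langle v,E(u)\rangle g_1$, cut off in $v$, makes this sheet minimal again.
The correction vanishes at $p$.
It is quadratic in $\rd u$, so it does not affect the first variation of $\{u=0\}$.
Correct the second sheet in the same way.
We have kept $\Sigma$ minimal and changed the inner products between the two tangent planes by an arbitrary small matrix $B$.
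Up to $\mathrm{O}(4)$, this produces all nearby pairs of planes.

\medskip
For the third condition, identify $\Sigma(g)$, $Z_0$, and $N$ with a fixed model, continuously in $g$.
Fix one of the countably many families of covers from the proof of Proposition~\ref{Prop_Sard}, with $a$ in a closed ball.
We claim that the set of $g$ for which a member of this family has a non-zero stationary Jacobi field is closed.
Let $g_\nu\to g$ and $a_\nu\to a$, and let $\varphi_\nu$ be such fields with unit $L^2$--norm.
The equation $I(\varphi_\nu)=0$ bounds them in $W^{1,2}$.
A subsequence converges weakly, and in $L^2$, to a non-zero Jacobi field $\varphi$.
Since $I(\varphi)=0$ as well, the convergence is strong in $W^{1,2}$.
Hence $\varphi$ is stationary.

To see that this set has empty interior, we use a conformal change as in \cite{Whi17}.
Choose $b$ as in Proposition~\ref{Prop_Sard}, vanishing near $Z_0$.
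Let $\varrho$ be a smooth function on $M$ which equals $\frac14b\cdot\dist(\cdot,\Sigma)^2$ near $\Sigma$.
The surface $\Sigma$ is minimal for $e^{2t\varrho}g$, and $\mathcal{R}$ is replaced by $\mathcal{R}-tb$.
Now apply Proposition~\ref{Prop_Sard}.
\end{proof}

\section{Degenerating sequences}

We rely on the standard compactness theory for minimal surfaces of bounded total curvature.

\begin{theorem}\label{Thm_Compactness}
There is an $\epsilon_0>0$ with the following property.
Let $f_k\colon S_k\to M$ be minimal immersions of closed surfaces with uniformly bounded area and $\int|\II|^2$.
Regard them either as maps to $M$, or as maps to pointed rescalings of $M$ converging to $\R^4$.
After passing to a subsequence, the following hold.
\begin{enumerate}
\item Away from a finite set, $f_k$ converges smoothly, with locally finite multiplicity, to a proper minimal immersion.
Every neighborhood of a point of the finite set carries $\int|\II|^2\ge\epsilon_0$ for large $k$.
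\item Compact subsurfaces of the domain of the limit embed into $S_k$ for large $k$.
\item Each component of the limit is conformally a closed surface with finitely many punctures.
It extends as a weakly conformal harmonic map across the punctures which lie over the finite set.
If the limit is a map $x$ to $\R^4$, then $\partial x$ has poles at the remaining punctures.
\end{enumerate}
\end{theorem}

The first two assertions follow from the monotonicity formula and $\epsilon$--regularity \cite{CS85,And85}; see also \cite{Whi16}.
The third follows from the removable singularity theorem \cite{SU81} and from \cite{CO67}.

\medskip
For the rest of the article, $g$ is regular and $f_k\colon S_k\to M$ is a sequence of pairwise distinct simple minimal surfaces without null handles, with $\area(f_k)\le\Lambda$ and $\chi(S_k)\ge-\Lambda$.
We will derive a contradiction.

The Gauss equation and the Gauss--Bonnet formula bound $\int|\II|^2$.
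Monotonicity gives $\area(S_k\cap B_r)\le Cr^2$ for all small balls.
After passing to a subsequence, the images converge in Hausdorff distance to the image $V$ of a finite collection $\Sigma\to M$ of distinct simple minimal surfaces.
Let $\cS\subset V$ consist of the finite set from Theorem~\ref{Thm_Compactness} together with the double points.
Let $Z\subset\Sigma$ be its preimage.

There are only finitely many coverings of $\Sigma\setminus Z$ of given degree.
We may thus assume that there is a fixed cover $\pi\colon\hat\Sigma\to\Sigma$, unbranched outside $Z$, such that, outside shrinking neighborhoods of $\cS$, the surface $S_k$ is the normal graph of a section $w_k$ of $\pi^*N$.
Set
\[
h_k:=\|\dist(f_k,V)\|_{L^2(S_k)}.
\]
We have $h_k\to0$.
Moreover, $h_k>0$ for large $k$, since only finitely many simple minimal surfaces have image in $V$.
Interior estimates for the minimal surface system give
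\begin{equation}\label{Eq_Interior}
\|w_k\|_{C^\ell(K)}\le C_{K,\ell}\,h_k\quad\text{for every compact }K\subset\hat\Sigma\setminus\pi^{-1}(Z).
\end{equation}
The purpose of this section is to control $S_k$ near a point $p\in\cS$.
From now on $B_r$ denotes the ball centered at $p$.

Through $p$ pass one or two sheets $\Sigma_i$ of $V$, with tangent planes $P_i$.
For each sheet choose Fermi coordinates $(u,v)$ centered at $p$.
Here $u$ is an isothermal coordinate on $\Sigma_i$, and $v$ gives the normal vector in an orthonormal frame.
Define:
\begin{itemize}
\item $d_i:=|v|$, the distance to $\Sigma_i$;
\item $\theta_i(\tau):=|\rd v|_\tau|$, the \textbf{tilt} of a tangent plane $\tau$, and $\theta:=\min_i\theta_i$;
\item $\omega_i$, the pull-back under $(u,v)\mapsto u$ of an area form of $\Sigma_i$. It is closed.
\end{itemize}
Fix $\eta_0>0$ so small that, near $p$, no plane has both $\theta_1\le\eta_0$ and $\theta_2\le\eta_0$, and a plane with $\theta_i\le\eta_0$ is a graph over the $u$--plane.
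Orient such a plane by $\omega_i$, and denote its slope by $m$.
On it, the area form minus $\omega_i$ equals $\lambda_i(u,v,m)\,\rd u^1\wedge\rd u^2$.
Since $\Sigma_i$ is minimal,
\begin{equation}\label{Eq_Lambda}
\lambda_i=q_i+O\big((|v|+|m|)^3\big)\quad\text{with}\quad q_i=\tfrac12|m|^2+O(|v||m|+|v|^2).
\end{equation}
Here $q_i$ is a quadratic form in $(v,m)$, namely the density of $\frac12I$.
The coefficient of $|m|^2$ does not depend on $u$.

For a vector field $X$ tangent to $\Sigma_i$, set
\[
F_i^X(\tau):=\dv_\tau X-(\mathcal{L}_X\omega_i)(\tau).
\]
This is the rate of change of $\lambda_i\,\rd u^1\wedge\rd u^2$ under the flow of $X$, per unit area.
The flow preserves $\Sigma_i$, so $F_i^X=O(d_i^2+\theta_i^2)$.

Let $\rho>0$ be small, with $\overline{B_{2\rho}}\cap\cS=\{p\}$.
Set
\[
\cE_k:=\int_{S_k\cap B_\rho}\theta^2\quad\text{and}\quad\sigma_k:=\sqrt{\cE_k+h_k^2}.
\]
Then $\sigma_k\to0$.
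Below, $C$ denotes constants which are independent of $k$, $\rho$, and the parameters $\eta,\delta$.

The next result says that the region where $S_k$ is not nearly parallel to a sheet is small compared to $\sigma_k$.
This is where bridges enter.

\begin{prop}\label{Prop_Holes}
Let $0<\eta\le\eta_0$ and $0<\delta\le1$.
For large $k$ there are compact subsurfaces $T_k\subset S_k$, possibly empty, whose images shrink to $p$, such that
\[
\area(T_k)\le C\delta^2\sigma_k^2,\qquad\length(\partial T_k)\le C\delta\sigma_k,
\]
and $\theta\le\eta$ on $(S_k\cap B_{2\rho})\setminus T_k$.
\end{prop}

\begin{proof}
Let $Y_k$ be the set of $y\in B_{2\rho}$ such that the ball of radius $\delta\sigma_k$ about $y$ carries $\int|\II|^2\ge\epsilon_0$.
These sets shrink to $p$.
Since the total curvature is bounded, $Y_k$ is covered by at most $C$ balls of radius $2\delta\sigma_k$.
Take the sum of standard cut-off functions for these balls.
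By the coarea formula and the area bound, a suitable regular superlevel set $T_k$ of this function on $S_k$ contains $S_k\cap Y_k$ and satisfies the two estimates.

Suppose that, along a subsequence, there are $x_k\in S_k\cap B_{2\rho}$ with $f_k(x_k)\notin Y_k$ and $\theta(x_k)>\eta$.
Away from $p$ the tilt tends to zero, so $f_k(x_k)\to p$.
Rescale by $\sigma_k^{-1}$ about $f_k(x_k)$ and apply Theorem~\ref{Thm_Compactness}.
The convergence is smooth near the origin.
Let $x$ be the component of the limit, in $T_pM=\R^4$, which contains the limit of $x_k$.
It satisfies $\theta\ge\eta$ at that point, and
\[
\int\theta^2\le\limsup_{k\to\infty}\cE_k/\sigma_k^2\le1.
\]
In the limit, $\theta_i(\tau)$ is the norm of the projection $\tau\to P_i^\perp$.

At each end of $x$ the tangent plane has a limit, and the end has infinite area.
The limit must therefore be one of the planes $P_i$.
On that end, the component of $x$ in $P_i^\perp$ is harmonic and has finite Dirichlet integral.
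Hence it is bounded.

If there is only one sheet through $p$, then the component of $x$ in $P_1^\perp$ extends to a harmonic function on a closed surface.
It is constant, so $\theta=0$ on $x$.
This is a contradiction.

Suppose that there are two sheets.
Compact subsurfaces of the domain of $x$ embed into the part of $S_k$ which is mapped to a small ball.
As $f_k$ has no null handle, this domain is a punctured sphere or a punctured projective plane.
In the second case pass to the orientation cover.
Since $(P_1,P_2)$ is not exceptional, the image of $x$ lies in an affine plane.
That plane is parallel to $P_1$ or $P_2$, and again $\theta=0$ on $x$.
\end{proof}

The complement of $T_k$ in $S_k\cap B_{2\rho}$ is the disjoint union of the sets $\Omega_k^i$ on which $\theta_i\le\eta_0$.
Each of them is a union of components.
Write $\Omega_k$ for the union.
Define $\psi$ on $\Omega_k$ by $\psi:=d_i$ on $\Omega^i_k$.
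Then
\[
\dist(f_k,V)\le\psi\quad\text{and}\quad|\nabla\psi|\le\theta.
\]

\begin{prop}\label{Prop_Two}
Let $X$ be a vector field which is tangent to $V$ and supported in $B_{2\rho}$, and let $0<r\le\rho$.
For large $k$,
\begin{align}
\Big|\sum_i\int_{\Omega_k^i}F_i^X\Big|&\le C_X\,\delta^2\sigma_k^2,\label{Eq_FirstVariation}\\
\|\psi\|_{L^2(\Omega_k\cap B_r)}&\le Cr\sigma_k+C\int_{S_k\cap\partial B_r}\psi.\label{Eq_Sobolev}
\end{align}
The constant $C_X$ depends on $X$ only through its germ at $p$.
\end{prop}

\begin{proof}
Since $S_k$ is minimal, $\int_{S_k}\dv X=0$.
The contribution of $T_k$ is $O(\delta^2\sigma_k^2)$.
By Stokes' theorem, $\int_{\Omega_k^i}\mathcal{L}_X\omega_i$ is the integral of $i_X\omega_i$ over some of the components of $\partial T_k$.
The integral of a smooth $1$--form over a closed curve of length $L$ in a small ball is $O(L^2)$.
This proves \eqref{Eq_FirstVariation}.

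The Sobolev inequality on minimal surfaces \cite{MS73,HS74} gives
\[
\|\psi\|_{L^2(\Omega_k\cap B_r)}\le C\int_{\Omega_k\cap B_r}\theta+C\int_{\partial T_k}\psi+C\int_{S_k\cap\partial B_r}\psi.
\]
The first term is at most $Cr\sqrt{\cE_k}$ by the area bound.
The second is at most $Cr\sigma_k$, because $\psi\le r$.
\end{proof}

\begin{prop}\label{Prop_Energy}
If $\rho$ is sufficiently small, then $\sigma_k/h_k$ is bounded.
\end{prop}

\begin{proof}
Choose coordinates centered at $p$ in which the sheets are coordinate planes.
Let $X$ be the radial vector field of these coordinates, cut off between $B_\rho$ and $B_{2\rho}$.
It is tangent to $V$ and satisfies $\nabla X(p)=\mathrm{id}$.

Work in the Fermi coordinates $y=(u,v)$ of $\Sigma_i$, on $B_\rho$.
The flow of $X$ moves $u$ with speed $O(|y|)$ and $v$ with speed $O(|v|)$.
It dilates $\rd u^1\wedge\rd u^2$ at the rate $2+O(|y|)$.
The rate of change of the slope $m$ is a smooth function of $(y,m)$ which vanishes for $y=0$, and also for $v=0$, $m=0$.
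Hence it is $O(|v|+|y||m|)$.
Therefore, the rate of change of $\lambda_i\,\rd u^1\wedge\rd u^2$ has density
\[
2\lambda_i+O\big(|y||m|^2+|v||m|+|v|^2\big).
\]
By \eqref{Eq_Lambda}, there is a $c>0$ such that, for $\rho$ and $\eta$ small,
\[
F_i^X\ge c\,\theta^2-C\psi^2\quad\text{on }\Omega_k^i\cap B_\rho.
\]

On $B_{2\rho}\setminus B_\rho$ we have $|F_i^X|\le C_\rho h_k^2$ by \eqref{Eq_Interior}.
Also $\psi\le C_\rho h_k$ on $\partial B_\rho$.
Combining \eqref{Eq_FirstVariation} and \eqref{Eq_Sobolev}, and adding the contribution of $T_k$ to $\cE_k$, we obtain
\[
\cE_k\le C(\rho^2+\delta^2)\sigma_k^2+C_\rho h_k^2
\]
for large $k$.
Choose $\rho$ and $\delta$ so that $C(\rho^2+\delta^2)\le\frac12$.
\end{proof}

\section{Proof of the finiteness theorem}

By Proposition~\ref{Prop_Generic}, Theorem~\ref{Thm_Main} follows once we show that the sequence $(f_k)$ cannot exist.
The next result contradicts the third condition in Definition~\ref{Def_Regular}.

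\begin{prop}
A subsequence of $w_k/h_k$ converges to a non-zero stationary Jacobi field on $\pi\colon\hat\Sigma\to\Sigma$.
\end{prop}

\begin{proof}
For each $p\in\cS$ fix $\rho$ as in Proposition~\ref{Prop_Energy}.
Constants may now depend on $\rho$.
In particular, $\sigma_k\le Ch_k$.

\setcounter{step}{0}
\begin{step}
The limit exists and is a Jacobi field on $\hat\Sigma$.
\end{step}

By \eqref{Eq_Interior}, a subsequence converges in $C^\infty_{\mathrm{loc}}$ on $\hat\Sigma\setminus\pi^{-1}(Z)$ to a solution $\varphi$ of the Jacobi equation.
Since $\cE_k\le Ch_k^2$, the Dirichlet integral of $\varphi$ is finite.
Points have capacity zero, so $\varphi$ extends to a weak solution in $W^{1,2}(\hat\Sigma,\pi^*N)$.
It is therefore smooth and, in particular, bounded.

\begin{step}
The limit is non-zero.
\end{step}

Since $\varphi$ is bounded, \eqref{Eq_Sobolev} gives
\begin{equation}\label{Eq_NoConcentration}
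\limsup_{k\to\infty}h_k^{-1}\|\psi\|_{L^2(\Omega_k\cap B_r)}\le Cr.
\end{equation}
The $L^2$--norm of $\dist(f_k,V)$ on $T_k$ is at most $Crh_k$ as well.
Thus no part of the norm $h_k$ concentrates at $\cS$, and $\|\varphi\|_{L^2}=1$.

\begin{step}
The limit is stationary.
\end{step}

Let $p\in\cS$ be a point which is not a double point, and use the Fermi coordinates of the single sheet through $p$.
Let $X$ be supported in $B_{2\rho}$ and equal to $\beta(u)\,\partial/\partial u^a$ near $V$.
Here $a\in\{1,2\}$, and $\beta$ is a cut-off function which equals one near $u=0$.
Near $V$, the flow of $X$ is a motion.

Let $r$ be so small that $X=\partial/\partial u^a$ on $B_r$.
There the density of $F_1^X$ is $\partial\lambda_1/\partial u^a$.
The coefficient of $|m|^2$ in \eqref{Eq_Lambda} is constant, so
\[
|F_1^X|\le C(\theta^3+\psi\theta+\psi^2)\quad\text{on }\Omega_k\cap B_r.
\]
Using $\theta\le\eta$, Proposition~\ref{Prop_Energy}, and \eqref{Eq_NoConcentration}, we find
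\[
\limsup_{k\to\infty}h_k^{-2}\int_{\Omega_k\cap B_r}|F_1^X|\le C(\eta+r).
\]

Outside $B_r$ the convergence $w_k/h_k\to\varphi$ is smooth.
Hence $h_k^{-2}\int_{\Omega_k\setminus B_r}F_1^X$ converges to one half of the integral defining the left-hand side of \eqref{Eq_Stationary}, taken over the part of $\hat\Sigma$ which is mapped outside $B_r$.
By \eqref{Eq_FirstVariation}, this limit is $O(\eta+r+\delta^2)$.
Letting $\eta$, $\delta$, and $r$ tend to zero proves \eqref{Eq_Stationary} for the flow of $X$.

The velocities of these motions span the tangent spaces of $\Sigma$ at the points of $Z\setminus Z_0$.
By Proposition~\ref{Prop_Velocity}, $\varphi$ is stationary.
\end{proof}

This completes the proof of Theorem~\ref{Thm_Main}, and with it that of Theorem~\ref{Thm_Spheres} and Corollary~\ref{Cor}. \qed

\end{document}
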